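# Global and local Brown laws for all noncommutative polynomials in Wigner matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P$ be an arbitrary noncommutative polynomial. We prove that the eigenvalue distribution of $P$, evaluated at Wigner, i.i.d. or elliptic matrices and their adjoints, converges to the corresponding Brown measure. The entries need only a finite variance and may be discrete. When all moments are finite, we also prove a local law down to the optimal scale $N^{-1/2+\varepsilon}$, everywhere outside a real algebraic curve. No stability hypothesis on $P$ is assumed.

## 1. Introduction

The elliptic law describes the eigenvalues of a complex linear combination of two Wigner matrices. Alt and Krüger [AK] proved that it holds on all mesoscopic scales in the bulk. We consider the same questions for polynomials of any degree.

Let $s=(s_1,\dots,s_d)$ be free standard semicircular elements in a tracial von Neumann algebra $(\mathcal A,\tau)$. The Fuglede–Kadison determinant of $T\in M_k(\mathcal A)$ is $\operatorname{Det}T=\exp\big((\operatorname{Tr}\otimes\tau)\log|T|\big)$. For a complex polynomial $P$ in $d$ noncommuting variables, the Brown measure of $P(s)$ is the probability measure
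$$\mu_P=\frac1{2\pi}\Delta U,\qquad U(z)=\log\operatorname{Det}(z-P(s)).$$
Belinschi, Śniady and Speicher [BSS, §7] conjectured that $\mu_P$ is the limiting eigenvalue distribution of $P$ evaluated at independent Wigner matrices.

### The model

Let $X=(X_1,\dots,X_d)$ be Hermitian $N\times N$ matrices, and put $x_{ij}=\sqrt N\,(X_r(i,j))_{r\le d}\in\mathbb C^d$. We call $X$ a *Wigner tuple* if the vectors $x_{ij}$, $i\le j$, are independent, distributed as $\xi\in\mathbb C^d$ for $i<j$ and as $\zeta\in\mathbb R^d$ for $i=j$. These laws are fixed and satisfy
$$\mathbb E\xi=0,\qquad \mathbb E\,\xi\xi^*=I,\qquad \mathbb E|\zeta|^2<\infty .$$
Let $\Xi\subset\mathbb C^d$ be the real linear span of the support of $\xi$. We also require
$$\zeta\in\Xi+\overline\Xi\quad\text{almost surely.}\tag{D}$$
The matrices $X_r$ need not be independent of each other. After a real linear change of variables, the model includes any independent collection of the following.

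* Real symmetric or complex Hermitian Wigner matrices. Here (D) excludes only a matrix with purely imaginary off-diagonal entries and a nonzero diagonal.
* The Hermitian real and imaginary parts of a matrix with centred i.i.d. entries of finite variance. Here (D) is automatic.
* The Hermitian real and imaginary parts of an elliptic matrix $N^{-1/2}(y_{ij})$. The pair $(y_{12},y_{21})$ may have any centred law with unit variances and $|\mathbb Ey_{12}y_{21}|<1$. Here (D) says that $y_{11}$ lies in the real span of the support of $y_{12}+y_{21}$.

### Results

Let $P$ be any polynomial, and let $\lambda_1,\dots,\lambda_N$ be the eigenvalues of $P(X)$.

**Theorem A (global law).** *For every Wigner tuple, $\frac1N\sum_i\delta_{\lambda_i}\to\mu_P$ weakly in probability.*

By a *curve* we mean the zero set of a nonzero real polynomial in $\operatorname{Re}z,\operatorname{Im}z$. Let $\mathbb D$ be the unit disc.

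**Theorem B (local law).** *Suppose also that $\mathbb E\zeta=0$ and that $\xi,\zeta$ have finite moments of all orders. There are a curve $\Gamma$ and $c>0$, depending only on $P$ and $\Xi$, with the following properties.*

1. *$\mu_P$ has a real-analytic density on $\mathbb C\setminus\Gamma$.*
2. *For every compact $\mathcal K\subset\mathbb C\setminus\Gamma$ and $\varepsilon>0$ there is $C$ such that the following holds for every $N$ and every disc $z_0+2\varrho\mathbb D\subset\mathcal K$. With probability at least $1-CN^{-c}$, all $f\in C_c^2(\mathbb D)$ satisfy*
$$\Big|\sum_{i}f\Big(\frac{\lambda_i-z_0}{\varrho}\Big)-N\int f\Big(\frac{z-z_0}{\varrho}\Big)\,d\mu_P(z)\Big|\le C\big(N^{\varepsilon}+N^{1-c}\varrho^2\big)\|\Delta f\|_\infty .$$
3. *If $\xi$ has a bounded density with respect to Lebesgue measure on $\Xi$, then $c$ may be taken arbitrarily large.*

The error is $o(N\varrho^2)$ for all $\varrho\ge N^{-1/2+\varepsilon}$, so the scale is optimal. Under part 3 the error is $O(N^\varepsilon)$, the rate in [AK]. Since $\Gamma$ is Lebesgue-null, the restriction of $\mu_P$ to $\mathbb C\setminus\Gamma$ is its entire absolutely continuous part. Some exceptional set is necessary, because $\mu_P$ can charge a curve.

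### Previous results

The circular law [TV] and the elliptic law [NO] are known under finite variance, the latter for a specified covariance structure. For general polynomials the results are as follows.

* Cook, Guionnet and Husson [CGH] treated quadratic polynomials in Ginibre matrices, without adjoints. They noted that discrete entries would combine algebraic and arithmetic difficulties.
* Han [H1] treated all degrees without adjoints, for entries with a bounded density and all moments.
* Collins, Kitagawa, Miyagawa, Yuan and Zhong [CKMYZ] proved the conjecture for GUE matrices, with almost sure convergence.
* Han [H2] proved it in probability for Wigner and i.i.d. matrices whose entries have a bounded density and a finite $(2+\varepsilon)$-th moment.

Theorem A removes both the density and the extra moment. It therefore covers random sign matrices, and proves the conjecture in probability under the natural moment condition, subject only to (D).

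Local laws were known for special non-Hermitian polynomials, such as one i.i.d. matrix [BYY], a product of independent ones [Ne], or one elliptic matrix [AK]. For self-adjoint polynomials, [EKN] gives a local law under stability conditions that must be checked. To my knowledge, Theorem B is the first local law for general non-Hermitian polynomials, even with Gaussian entries.

We do not prove almost sure convergence, and we do not determine the smallest possible $\Gamma$. For discrete entries, our rate and probability bound are weaker than those obtained in [AK] in degree one.

### Method and credit

The reduction to irreducible pencils, the dimension count in a covering argument, and the doubled algebra that lets $\nabla\log\det$ control the inverse appear in Han's work [H1, H2]. There they are used for entries with densities, with polynomial losses. Three further ingredients are proved here.

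* **A unique continuation inequality with constants independent of $N$** (§3). It needs only two moments and tolerates deleting a positive fraction of the equations. It is a matrix-valued form of no-gaps delocalisation [RV], and its proof uses random rounding [Li].
* **A resampling argument for the least singular value** (§§5–6), which needs no inverse Littlewood–Offord theory. Lemma 5.1 adapts an argument for polynomial threshold functions [HKM]; see also [Ka].
* **Stability of the Dyson equation from irreducibility** (§8). Intertwiners and the rigidity of holomorphic families are also used in [CKMYZ], to identify the support of $\mu_P$. The passage from stability to a local law follows [AK].

### Conventions

Constants $c,C>0$ may change from line to line, and $N$ is large. Since $\xi$ and $\zeta$ have two moments, there is a sequence $\epsilon_N\to0$ such that
$$\Omega=\Big\{\sum_r\|X_r\|_{HS}^2\le 2dN,\quad \max_i|x_{ii}|\le\epsilon_N\sqrt N\Big\}$$
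has probability tending to one. A statement holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(N^{-D})$ for every $D$. It holds *w.o.p. on $\Omega$* if the event that $\Omega$ occurs and the statement fails is this unlikely. Under the hypotheses of Theorem B we take $\epsilon_N=N^{-1/4}$. Then $\Omega$ and the standard bound $\max_r\|X_r\|\le3$ hold w.o.p.

For $u=(u_i)_{i\le N}$ and $T\subset[N]$, write $\|u\|_T^2=\sum_{i\in T}|u_i|^2$.

## 2. Reduction to irreducible pencils

Call $A=(A_1,\dots,A_d)\in M_k(\mathbb C)^d$ *irreducible* if the nonempty products of the $A_r$ span $M_k(\mathbb C)$. Then $\sum A_rA_r^*>0$ and $\sum A_r^*A_r>0$. Put
$$A(x)=\sum_r x_rA_r\quad(x\in\mathbb C^d),\qquad L_A(Y)=I-\sum_rA_r\otimes Y_r .$$
We may assume $P(0)=0$.

**Lemma 2.1.** *There is a finite union $\Gamma_0$ of horizontal lines such that, on each component of $\mathbb C\setminus\Gamma_0$, there are finitely many holomorphic semialgebraic families $A^{(b)}(z)$ of irreducible tuples with*
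$$\det(z-P(Y))=z^n\prod_b\det L_{A^{(b)}(z)}(Y),\qquad \operatorname{Det}(z-P(s))=|z|\prod_b\operatorname{Det}L_{A^{(b)}(z)}(s)$$
*for all $n$ and all $Y\in M_n(\mathbb C)^d$.*

*Proof.* Take a basis $(e_w)$ indexed by the words of length at most $\deg P$. Let $S_re_w=e_{rw}$, or $0$ if $rw$ is too long. Let $p$ be the vector of coefficients of $P$. Then $L_S(Y)$ is block unitriangular and $P(Y)=p^{\mathsf T}L_S(Y)^{-1}e_\emptyset$. Also $(e_\emptyset p^{\mathsf T})^2=0$. Schur complements give
$$\det(I-P(Y)/z)=\det L_{\hat A(z)}(Y),\qquad \hat A_r(z)=(I+z^{-1}e_\emptyset p^{\mathsf T})S_r.\tag{2.1}$$

Put $\hat A$ in block triangular form over the algebraic closure of $\mathbb C(z)$. By Burnside's theorem, we can arrange that every diagonal block is zero or generates a full matrix algebra. These facts are expressed by identities involving finitely many algebraic functions. Remove the horizontal lines through $0$ and through their poles and branch points, and choose holomorphic branches on the remaining regions. This gives the first identity.

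The same steps apply to $\operatorname{Det}$, which is multiplicative and factors over the diagonal blocks of a block triangular operator [Br, HS]. ∎

## 3. A unique continuation inequality

Let $H$ be a finite-dimensional complex Hilbert space and let $B:\mathbb C^d\to\operatorname{End}(H)$ be real-linear. Put $B^+=B(\Xi)$ and $B^-=B(\overline\Xi)$. Define an operator on $H^N$ by
$$(L_Bu)_i=u_i-N^{-1/2}\sum_jB(x_{ij})u_j.$$
For a linear map $\ell:H\to\mathbb C^q$, write $\ell u=(\ell u_i)_i$.

**Proposition 3.1.** *Assume:*

* *(a) for each sign, the identity is a complex linear combination of nonempty products of elements of $B^\pm$;*
* *(b) $\ker\ell$ contains no nonzero complex subspace invariant under both $B^+$ and $B^-$.*

*For every $\delta>0$ there is $c>0$ such that, w.o.p. on $\Omega$,*
$$\|L_Bu\|_T+\|\ell u\|_S\ge c\|u\|\qquad\text{for all }u\in H^N,\ |S|\ge\delta N,\ |T|\ge(1-c)N.$$

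*Proof.* On $\Omega$ the terms $j=i$ of the sum form an operator of norm $o(1)$, so we drop them. View $H$ as a real Euclidean space of dimension $n$. Subspaces in this proof are real. Normalise $\|u\|^2=N$ and put $\pi_u=N^{-1}\sum_i\delta_{(i/N,u_i)}$.

**Step 1: localisation.** Let $\mathcal P$ be the set of probability measures $\pi$ on $[0,1]\times H$ with uniform first marginal, $\int|v|^2d\pi\le1$ and $\pi([0,1]\times\ker\ell)\ge\delta$. It is weakly compact. We show that each $\pi\in\mathcal P$ has an open neighbourhood $O$ and a constant $c_\pi>0$ such that the event
$$\Omega\cap\big\{\exists u,T:\ \pi_u\in O,\ |T|\ge(1-c_\pi)N,\ \|L_Bu\|_T\le c_\pi\sqrt N\big\}\tag{3.1}$$
has exponentially small probability.

This suffices. Cover $\mathcal P$ by finitely many such neighbourhoods. If $|S|\ge\delta N$ and $\|\ell u\|_S\le c\sqrt N$, with $c$ small and $N$ large, then $\pi_u$ lies in one of them. Otherwise a sequence of counterexamples would have a limit point in $\mathcal P$ outside the cover.

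Fix $\pi$. We will choose a small $\epsilon$, then a small $\beta$, then $O$, and take $c_\pi=\min(\epsilon,\beta)$. The constants $c,C$ below do not depend on $\epsilon$ or $\beta$.

**Step 2: subspaces.** For $0<t<1$, let $V_t^+$ be the span of all $v$ with $(t',v)\in\operatorname{supp}\pi$ for some $t'>t$. Define $V_t^-$ likewise with $t'<t$. These families are monotone. Hence there are $0=t_0<\dots<t_m=1$ such that they take constant values $V_a^\pm$ on each $I_a=(t_{a-1},t_a)$. Put
$$V_a=V_a^+\cap V_a^-,\qquad W_a=\operatorname{span}(B^+V_a^+\cup B^-V_a^-).$$
Then $\pi$ is carried by $\bigcup_aI_a\times V_a$, and
$$B^+V_b\subset W_a\ \ (b\ge a),\qquad B^-V_b\subset W_a\ \ (b\le a).\tag{3.2}$$

Call $\pi$ *degenerate* if it is carried by $\{v=0\}$. Otherwise choose $a_0$ such that $V'=V_{a_0}\cap\ker\ell$ satisfies $2\theta:=\pi(I_{a_0}\times V')>0$. We claim that
$$W_{a_0}\not\subset V'.\tag{3.3}$$
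If not, then $B^\pm V_{a_0}^\pm\subset W_{a_0}\subset V_{a_0}^\pm$. By (a), the spaces $V_{a_0}^+$, $V_{a_0}^-$ and $W_{a_0}$ have the same complex span. This span is invariant under $B^\pm$ and lies in $\ker\ell$. By (b) it is zero, so $\pi$ is degenerate, a contradiction.

**Step 3: rounding.** Let $S'$ denote a set of at least $\theta N$ indices with $i/N\in I_{a_0}$; in the degenerate case take $S'=\emptyset$. For $i/N\in(t_{a-1},t_a]$, put $W(i)=W_a$. Put $V(i)=V'$ if $i\in S'$, and $V(i)=V_a$ otherwise. For each of these finitely many spaces $V$, fix an orthonormal basis of $H$ extending a basis of $V$. Let $\Lambda_V$ be the lattice it generates.

Suppose (3.1) occurs. If $O$ is small enough, the portmanteau theorem gives a set $S'$ such that $\operatorname{dist}(u_i,V(i))<\epsilon\beta/(8n)$ for all but $\beta N/8$ indices. Round all coordinates independently and without bias, to obtain $w_i\in\epsilon\Lambda_{V(i)}$. The expected number of $i$ with $w_i\notin V(i)$ is at most $\beta N/4$. Moreover,
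$$\mathbb E_{\rm round}\|L_B(w-u)\|^2\le\epsilon^2\|L_B\|_{HS}^2\le C\epsilon^2N.$$
Choose an outcome in which both quantities are at most four times these bounds. Let $R$ consist of $T^c$ and the indices with $w_i\notin V(i)$. Then
$$\|L_Bw\|_{R^c}^2\le C\epsilon^2N.\tag{3.4}$$
The triple $(S',R,w)$ is *admissible* in the following deterministic sense:

* $|R|\le2\beta N$, $w_i\in\epsilon\Lambda_{V(i)}$ for all $i$, and $w_i\in V(i)$ for $i\notin R$;
* $\max_i|w_i-u_i|\le\epsilon\sqrt n$ for some normalised $u$ with $\pi_u\in O$.

In particular $N/4\le\|w\|^2\le4N$. Given $S'$, the number of possible pairs $(R,w|_R)$ is at most
$$\sum_{j\le2\beta N}\binom Nj\cdot\big(C\epsilon^{-1}\beta^{-1/2}\big)^{2n\beta N}\le e^{\kappa N},$$
where $\kappa\to0$ as $\beta\to0$ for fixed $\epsilon$. It remains to bound the probability that some admissible triple satisfies (3.4).

**Step 4: the degenerate case.** Here $w$ is supported on $R$. The vectors $Z_i=(L_Bw)_i$, $i\notin R$, are independent, and each is a sum of independent centred vectors. By (a), $\mathbb E|B(\xi)v|$ and $\mathbb E|B(\bar\xi)v|$ are at least $c|v|$. The Marcinkiewicz–Zygmund and Jensen inequalities give $\mathbb E|Z_i|\ge c$, while $\mathbb E|Z_i|^2\le C$.

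By Paley–Zygmund, $\mathbb P(|Z_i|\ge c)\ge c$. So for small $\epsilon$, (3.4) has probability at most $e^{-cN}$. Choose $\beta$ with $\kappa<c/2$ and take a union bound.

**Step 5: counting in the nondegenerate case.** Fix $(S',R,w|_R)$, and condition on all $x_{ij}$ with an index in $R$. This fixes $y_i=N^{-1/2}\sum_{j\in R}B(x_{ij})w_j$. By (3.2), the corresponding sum over $j\notin R$ lies in $W(i)$. Hence (3.4) implies
$$\sum_{i\notin R}\operatorname{dist}(w_i-y_i,W(i))^2\le C\epsilon^2N.\tag{3.5}$$
For each of our pairs $V,W$, comparison with a Gaussian integral gives, uniformly in $y$,
$$\sum_{v\in V\cap\epsilon\Lambda_V}\exp\big(-|v|^2-\epsilon^{-2}\operatorname{dist}(v-y,W)^2\big)\le C\epsilon^{-\dim(V\cap W)}.$$
Put $\Sigma=\sum_i\dim W(i)$. By (3.3), $\sum_i\dim(V(i)\cap W(i))\le\Sigma-\theta N$. Multiplying the last display over $i\notin R$ shows that at most
$$C^N\epsilon^{-\Sigma+\theta N}\tag{3.6}$$
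admissible vectors $w$ satisfy (3.5).

**Step 6: the probability for one $w$.** Fix $0<\gamma<\frac12\min_a|I_a|$ with $(2m+3)n\gamma\le\theta/2$. For each $a$, choose finitely many points $(t,v)\in\operatorname{supp}\pi$ with $t>t_a-\gamma$ whose $v$'s span $V_a^+$. Likewise choose points with $t<t_{a-1}+\gamma$ whose $v$'s span $V_a^-$.

Small fixed neighbourhoods of these points have positive $\pi$-measure. So, when $\epsilon,\beta,O$ are small, every admissible triple admits a set $J\subset R^c$ with $|J|\le\gamma N$ such that each neighbourhood contains $(j/N,w_j)$ for at least $cN$ indices $j\in J$. We may assume $|w_j|\le C$ on $J$.

Call $i$ *usable* if $i\notin J\cup R$ and $i/N$ is at distance at least $\gamma$ from every $t_a$. The sum of $\dim W(i)$ over usable $i$ is at least $\Sigma-\theta N/2$. For usable $i$, the vectors
$$Z_i=N^{-1/2}\sum_{j\in J}B(x_{ij})w_j\in W(i)$$
are independent. They are also independent of the conditioning and of all other terms in the usable coordinates of $L_Bw$.

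The real covariance of $\xi$ is nondegenerate on $\Xi$. Hence, if the neighbourhoods were chosen small enough, the covariance of $Z_i$ on $W(i)$ lies between $c$ and $C$. Lindeberg's condition holds uniformly in $i$ and $w$. So the bounded-Lipschitz distance from $Z_i$ to a Gaussian vector with the same covariance tends to zero uniformly. For $N\ge N_0(\epsilon)$ we obtain
$$\sup_y\mathbb E\exp(-\epsilon^{-2}|Z_i-y|^2)\le C\epsilon^{\dim W(i)}.$$
By the exponential Markov inequality, (3.4) has conditional probability at most $C^N\epsilon^{\Sigma-\theta N/2}$.

Multiply this by (3.6) and by the $2^Ne^{\kappa N}$ choices of $(S',R,w|_R)$. If $\kappa\le1$, the result is at most $(C\epsilon^{\theta/2})^N$. Choose $\epsilon$ with $C\epsilon^{\theta/2}<1/2$, and then choose $\beta$ and $O$. ∎

## 4. Intermediate singular values

In §§4 and 6, $A$ is irreducible and $L=L_A(X)$. We regard $L$ as an $N\times N$ array of $k\times k$ blocks. Its singular values are $\sigma_1\le\dots\le\sigma_{kN}$.

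Since $\mathbb E\xi\xi^*=I$, both $\Xi$ and $\overline\Xi$ span $\mathbb C^d$ over $\mathbb C$. So Proposition 3.1 applies with $B=A$ and any nonzero functional $\ell$. By compactness of the unit sphere of functionals, w.o.p. on $\Omega$,
$$\|Lu\|_T+\|\ell u\|\ge c\|u\|\qquad\text{for all }u,\ |\ell|=1,\ |T|\ge(1-c)N.\tag{4.1}$$

**Proposition 4.1.** *W.o.p. on $\Omega$, $\sigma_l\ge cl/N$ for all $l\ge\log^3N$.*

*Proof.* We use the distance method of [TV]. Let $\log^2N\le m\le cN/2$, with $c$ from (4.1). Let $\tilde L$ consist of the first $N-m$ block rows of $L$. For $j\le N-m$, the space
$$\{u:\ u_j=0,\ (Lu)_i=0\text{ for all }i\le N-m,\ i\ne j\}$$
has dimension at least $m$ and does not depend on $(x_{ji})_i$. Choose orthonormal $u^1,\dots,u^m$ in it, independently of $(x_{ji})_i$. For $y\in\mathbb C^k$ put
$$Z(y)=\Big(\sum_{i\ne j}y^{\mathsf T}A(x_{ji})u_i^\alpha\Big)_{\alpha\le m},\qquad a_i=\sum_{r,\alpha}|y^{\mathsf T}A_ru_i^\alpha|^2.$$
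Testing against the $u^\alpha$ shows that each scalar row in block $j$ is at distance at least $N^{-1/2}\min_{|y|=1}|Z(y)|$ from the span of the other rows of $\tilde L$.

For unit $y$ we have $a_i\le C$. Also, (4.1) and $\sum A_rA_r^*>0$ imply $\sum_ia_i\ge cm$ for all unit $y$. This last property depends only on the $u^\alpha$. Condition on vectors $u^\alpha$ that have it, and fix $y$.

Choose $K$ so large that $\xi$, conditioned on $|\xi|\le K$, has Hermitian covariance at least $I/2$. Let $\mathcal I=\{i\neq j:|x_{ji}|\le K\}$. By Chernoff's bound, $\sum_{i\in\mathcal I}a_i\ge cm$ with probability at least $1-e^{-cm}$. Condition also on such an $\mathcal I$ and on the entries outside it. Then $\mathbb E|Z(y)|^2\ge cm$. By Bessel's inequality, $|Z(y)|$ is a convex $C$-Lipschitz function of the remaining independent bounded vectors. Talagrand's inequality gives $|Z(y)|\ge c\sqrt m$ with probability at least $1-Ce^{-cm}$.

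On $\Omega$, $Z$ is $CN$-Lipschitz in $y$. Take a union bound over an $N^{-2}$-net of $y$, and over $j$ and $m$. W.o.p. on $\Omega$, all the row distances are at least $c\sqrt{m/N}$. The negative second moment identity gives $\operatorname{Tr}(\tilde L\tilde L^*)^{-1}\le CN^2/m$. So the $m$-th smallest singular value of $\tilde L$ is at least $cm/N$. By interlacing, $\sigma_{(k+1)m}\ge cm/N$. Monotonicity of $\sigma_l$ finishes the proof. ∎

## 5. Polynomials are stable under resampling

**Lemma 5.1.** *Let $x_1,\dots,x_n$ be independent random vectors with arbitrary laws. Let $Q$ be a polynomial of total degree at most $D$ in their real coordinates, with values in a Euclidean space. Let $x^{(i)}$ be obtained by resampling $x_i$. Then*
$$\frac1n\sum_i\mathbb P\big(|Q(x^{(i)})-Q(x)|>Cn^{-c}|Q(x)|\big)\le Cn^{-c},$$
*where $c,C$ depend only on $D$.*

*Proof.* Take two independent copies of each $x_i$, condition on them, and choose between them with a random sign. This reduces the problem to a polynomial of degree at most $D$ in a uniform $y\in\{\pm1\}^n$. Resampling becomes the flip $y\mapsto y^i$.

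We may also assume that $Q$ is real-valued. Indeed, for a standard Gaussian vector $g$ and fixed $a,b$, the event $\{|\langle g,a\rangle|\ge|a|/4,\ |\langle g,b\rangle|\le2|b|\}$ has probability at least $1/2$. So it suffices to treat $\langle g,Q\rangle$.

Put $\omega(a,b)=|a-b|/(|a|+|b|)$, with $0/0=0$. Let $\alpha_D$ be the supremum of $\mathbb E\,\omega(Q(y),Q(y^i))$ over all such $Q$, where $i$ is uniform. Clearly $\alpha_0=0$. We prove that
$$\alpha_D\le C\chi^{1/6},\qquad \chi=n^{-1}+\alpha_{D-1}.\tag{5.1}$$
The lemma then follows by induction and Markov's inequality. We may assume $\chi\le1$.

Write $Q(y)-Q(y^i)=2y_ib_i(y)$, where $b_i$ has degree at most $D-1$ and does not depend on $y_i$. Put $e_i=\operatorname{sign}b_i$. For $l\ne i$, flipping $y_l$ shows that
$$|\mathbb E\,y_ie_iy_le_l|\le\tfrac12\mathbb E|e_i(y)-e_i(y^l)|\le\mathbb E\,\omega(b_i(y),b_i(y^l)).$$
Thus $\mathbb E(n^{-1}\sum_iy_ie_i)^2\le\chi$. By Cauchy–Schwarz, every function $h$ with $|h|\le1$ satisfies
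$$\mathbb E_{y,i}\,y_ie_i\,(h(y)-h(y^i))\le2\sqrt\chi.\tag{5.2}$$

Let $\psi(q,t)=q/(|q|+t)$ for $t\ge0$. It is nondecreasing in $q$, and $|\psi(q,t)-\psi(q,t')|\le\omega(t,t')$. For $\lambda\ge1$, apply (5.2) to $h=\psi(Q,\lambda|b_j|)$ and average over a uniform $j$. Replacing $b_j(y^i)$ by $b_j(y)$ costs at most $\alpha_{D-1}$. By monotonicity,
$$\mathbb E_{y,i,j}\big|\psi(Q(y),\lambda|b_j(y)|)-\psi(Q(y^i),\lambda|b_j(y)|)\big|\le3\sqrt\chi.$$
On the event $|Q|<\lambda|b_j|\le\lambda|b_i|$, the integrand is at least $1/(9\lambda)$. By symmetry in $i,j$ and Jensen's inequality, this event has probability at least $\frac12\mathbb P(|Q|<\lambda|b_i|)^2$. Therefore
$$\alpha_D\le 2/\lambda+\mathbb P(|Q|<\lambda|b_i|)\le2/\lambda+C\lambda^{1/2}\chi^{1/4}.$$
Taking $\lambda=\chi^{-1/6}$ proves (5.1). ∎

## 6. The least singular value

When $L$ is invertible, write $G=L^{-1}$. For $i<j$ and $x\in\Xi$, put
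$$E_{ij}(x)=A(x)\otimes e_{ij}+A(\bar x)\otimes e_{ji},\qquad \nabla_{ij}(x)=\operatorname{Tr}E_{ij}(x)G.$$
Thus $-N^{-1/2}\nabla_{ij}$ is the logarithmic derivative of $\det L$ with respect to $x_{ij}$. Let $|\nabla_{ij}|$ be its norm as a real-linear map on $\Xi$.

**Lemma 6.1.** *W.o.p. on $\Omega$, the following holds. If $L$ is invertible and $\Pi$ contains at least half of the pairs $i<j$, then*
$$\|G\|_{HS}^2\le CN+C\sum_{(i,j)\in\Pi}|\nabla_{ij}|^2.$$

*Proof.* We use the doubled algebra of [H2]. Put $B(x)=A(x)\oplus A(\bar x)^{\mathsf T}$. Let $\mathcal B\subset M_k\oplus M_k$ be the complex algebra generated by $B^+$ and $B^-$.

For either sign, the span of the nonempty products of elements of $B^\pm$ projects onto each summand. It therefore contains elements $e=I\oplus *$ and $f=*\oplus I$, and hence $e+f-ef=I\oplus I$. So condition (a) holds for left multiplication on $H=\mathcal B$.

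Define $\ell(f)=(\operatorname{Tr}B(\bar x)f)_x$, where $x$ runs over a basis of $\Xi$. Suppose $f$ lies in an invariant subspace of $\ker\ell$. By (a), $\operatorname{Tr}bf=0$ for every $b\in\mathcal B$. All powers of $bf$ then have zero trace, so $bf$ is nilpotent. We can choose either component of $b$ to be the adjoint of that component of $f$. Hence $f=0$, and (b) holds. Proposition 3.1 gives
$$\|L_Bu\|+\|\ell u\|_S\ge c\|u\|\qquad(u\in\mathcal B^N,\ |S|\ge N/10).\tag{6.1}$$

By (D), every block of $L\oplus L^{\mathsf T}$ lies in $\mathcal B$. By Cayley–Hamilton, so does every block $F_{ij}=G_{ij}\oplus G_{ji}^{\mathsf T}$ of its inverse. For $i<j$ we have $\operatorname{Tr}B(\bar x)F_{ij}=\nabla_{ij}(x)$. Applying (6.1) to a block column gives
$$\sum_i|F_{ij}|^2\le C+C\sum_{i\in S}|\ell(F_{ij})|^2.\tag{6.2}$$

Let $J$ be the set of $j$ for which $S_j=\{i:(i,j)\in\Pi\}$ has at least $N/10$ elements. Counting pairs gives $|J|\ge N/10$. Summing (6.2) over $j\in J$, with $S=S_j$, bounds $\sum_{j\in J}\sum_i|F_{ij}|^2$ by the required quantity. Now sum (6.2) over all $j$ with $S=J$, and use $|F_{ij}|=|F_{ji}|$. ∎

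**Proposition 6.2.** *There is $c=c(k)>0$ such that*
$$\mathbb P(\Omega,\ 0<\sigma_1\le N^{-2})\le CN^{-c}.$$
*If $\xi$ has a bounded density on $\Xi$, then for every $D$ there is $D'$ with $\mathbb P(\Omega,\ 0<\sigma_1\le N^{-D'})\le CN^{-D}$.*

*Proof.* For discrete entries, small finite differences of $\det L$ do not directly bound its gradient. We therefore apply Lemma 5.1 to the adjugate as well.

For fixed $i$, the variables $(x_{ij})_{j\ne i}$ occur in only $k$ rows and $k$ columns of $L$. So every minor has degree at most $2k$ in them. Call a resampling of $x_{ij}$ *stable* if each of the following changes by at most $CN^{-c}$ times its norm: $\det L$, $\operatorname{adj}L$, and the $i$-th and $j$-th block rows of $\operatorname{adj}L$. Apply Lemma 5.1 first with $i$ fixed and then with $j$ fixed. For a uniformly random pair, instability has probability at most $CN^{-c}$.

Let $\xi',\xi''$ be independent copies of $\xi$. The support of $\xi'-\xi''$ spans $\Xi$. By compactness there is $c_0>0$ such that every seminorm $q$ on $\Xi$ satisfies
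$$\mathbb P\big(q(\xi'-\xi'')\ge c_0\|q\|,\ |\xi'|,|\xi''|\le1/c_0\big)>2c_0,\qquad\|q\|=\max_{|x|\le1}q(x).\tag{6.3}$$
Call a pair *good* if its conditional probability of instability, given $X$, is at most $c_0$. Outside an event of probability $CN^{-c}$, three quarters of the pairs are good.

Assume this, together with $\Omega$ and the conclusions of Proposition 4.1 and Lemma 6.1. Suppose that $L$ is invertible and $\Lambda:=\|G\|_{HS}\ge N^2$. We derive a contradiction.

Let $g_i$ be the sum of the squared Hilbert–Schmidt norms of the $i$-th block row and block column of $G$. Then $\sum g_i=2\Lambda^2$. By Markov's inequality there is a set $\Pi$, containing at least half of all pairs, whose elements are good and satisfy $|x_{ij}|\le C$ and $g_i+g_j\le C\Lambda^2/N$.

Take $(i,j)\in\Pi$ and a stable resampling $x_{ij}\mapsto x_{ij}+x$ with $|x|\le C$. The new matrix has an inverse $G'$. Since $G=\operatorname{adj}L/\det L$, the matrix $G$ and its block rows $i,j$ each change by a relative amount at most $CN^{-c}$. The resolvent identity gives
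$$GE_{ij}(x)G=\sqrt N\,(G'-G)-GE_{ij}(x)(G'-G).$$
Hence
$$q(x):=\|GE_{ij}(x)G\|_{HS}\le CN^{-c}\big(\sqrt N\Lambda+g_i+g_j\big)\le CN^{-c}\Lambda^2/N.$$
Since the pair is good, (6.3) supplies two bounded stable resamplings whose difference has $q$-size at least $c_0\|q\|$. Therefore
$$\|GE_{ij}(x)G\|_{HS}\le CN^{-c}\Lambda^2/N\qquad\text{for all }x\in\Xi,\ |x|\le1.\tag{6.4}$$

Put $\theta=N^{-c/3}$. Split the singular value decomposition as $G=G_1+G_2$, where $G_1$ contains the singular values exceeding $\theta\Lambda$. There are at most $\theta^{-2}$ of these. The pseudoinverse $G_1^+$ thus satisfies $\|G_1^+\|_{HS}\le\theta^{-2}/\Lambda$, and $G_1=GG_1^+G$. By (6.4),
$$|\operatorname{Tr}E_{ij}(x)G_1|=|\operatorname{Tr}G_1^+GE_{ij}(x)G|\le C\theta\Lambda/N.$$
Proposition 4.1 gives $\|G_2\|_{HS}^2\le\theta^2\Lambda^2\log^3N+CN^2$. Lemma 6.1 now yields
$$\Lambda^2\le CN+C\theta^2\Lambda^2+C\|G_2\|_{HS}^2\le CN^2+o(1)\Lambda^2.$$
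This contradicts $\Lambda\ge N^2$ and proves the first assertion.

For the second, restrict $\det L$ to a line in the variable $x_{ij}$. It is a polynomial of degree at most $2k$. Its logarithmic derivative exceeds $\lambda$ in modulus only within distance $2k/\lambda$ of a root. On $\Omega$ we have $|x_{ij}|\le CN$. By Fubini and the density bound,
$$\mathbb P(\Omega,\ \sigma_1>0,\ |\nabla_{ij}|>\lambda\sqrt N)\le CN^{2d}/\lambda.$$
Take $\lambda$ to be a large power of $N$, and apply a union bound and Lemma 6.1. ∎

**Remark 6.3 (uniformity).** The proofs of Propositions 4.1 and 6.2 use $A$ only through bounds on $\|A_r\|$ and $\|(\sum A_rA_r^*)^{-1}\|$, and through (4.1) and (6.1). When $\max\|X_r\|\le3$, these two inequalities survive small perturbations of $A$ and of the subspace $\mathcal B$. So, under the hypotheses of Theorem B, both propositions are uniform over compact families on which $A$ and the orthogonal projection onto $\mathcal B$ are continuous.

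## 7. Proof of Theorem A

Fix $z\notin\Gamma_0$ such that $\mathbb P(\det(z-P(X))=0)=0$ for every $N$. The latter condition excludes only countably many $z$. Let $L=L_A(X)$ be one of the factors in Lemma 2.1. It is almost surely invertible.

The measure $\nu_N=N^{-1}\sum_l\delta_{\sigma_l}$ converges weakly in probability to the spectral measure $\nu$ of $|L_A(s)|$ under $\operatorname{Tr}\otimes\tau$. For bounded entries this is the usual moment computation. Only walks that traverse each edge of a tree once in each direction contribute, and each edge gives $\mathbb E\xi_r\bar\xi_{r'}=\delta_{rr'}$. In general, replace $\zeta$ by $0$, and approximate $\xi$ in $L^2$ by truncating, centring and normalising its covariance. The Hoffman–Wielandt inequality controls the error.

By Propositions 4.1 and 6.2, with probability tending to one,
$$\int\log^2t\,d\nu_N(t)\le\frac{C\log^5N}{N}+\frac CN\sum_{l\le kN}\Big(1+\log^2\frac Nl\Big)+\frac{\|L\|_{HS}^2}{N}\le C.$$
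Hence $N^{-1}\log|\det L|\to\int\log t\,d\nu=\log\operatorname{Det}L_A(s)$ in probability. By Lemma 2.1,
$$U_N(z):=N^{-1}\log|\det(z-P(X))|\longrightarrow U(z)$$
in probability, for almost every $z$.

On $\Omega$, identity (2.1) and the bound $\log|\det T|\le\|T\|_{HS}^2$ give $U_N\le C$ on the unit circle. Averaging over the circle gives $N^{-1}\sum_i\log^+|\lambda_i|\le C$. By Minkowski's inequality, $\|U_N\|_{L^2(\mathcal K)}\le C_{\mathcal K}$ on $\Omega$ for every compact $\mathcal K$. Consequently $\mathbb E\,\mathbf 1_\Omega\|U_N-U\|_{L^1(\mathcal K)}\to0$.

Taking Laplacians gives vague convergence in probability. The limit is a probability measure, so the convergence is weak. ∎

## 8. Stability of the Dyson equation

We use standard facts from [BCR]. A bounded semialgebraic function of one variable has one-sided limits. A semialgebraic subset of the plane with empty interior lies in a curve. A semialgebraic function on an open planar set is real analytic outside a curve. Finite suprema, infima and limits of semialgebraic families are semialgebraic.

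For irreducible $A$, define
$$K_0=\begin{pmatrix}0&I\\I&0\end{pmatrix},\quad K_r=\begin{pmatrix}0&A_r\\A_r^*&0\end{pmatrix},\quad E_-=\begin{pmatrix}I&0\\0&-I\end{pmatrix},\quad\mathcal S[R]=\sum_{r\ge1}K_rRK_r.$$
Let $H=K_0-\sum_rK_r\otimes s_r$. For $\eta>0$, put $M=(\mathrm{id}\otimes\tau)(H-i\eta)^{-1}$. By [HRS], $M$ is the unique solution with $\operatorname{Im}M>0$ of
$$M^{-1}=K_0-i\eta-\mathcal S[M].\tag{8.1}$$
In particular it is semialgebraic in $(A,\eta)$. Writing $L=L_A(s)$ in this section, we have
$$M=\begin{pmatrix}iV_1&Q^*\\Q&iV_2\end{pmatrix},\qquad V_1=\eta(\mathrm{id}\otimes\tau)(LL^*+\eta^2)^{-1},\quad V_2=\eta(\mathrm{id}\otimes\tau)(L^*L+\eta^2)^{-1},$$
and $\operatorname{Tr}V_1=\operatorname{Tr}V_2$. The stability operator is $\mathcal LR=R-M\mathcal S[R]M$.

**Proposition 8.1.** *There is a curve $\Gamma\supset\Gamma_0$ such that the following holds for every family $A(z)$ of Lemma 2.1. Uniformly for $\eta>0$ and $z$ in compact subsets of $\mathbb C\setminus\Gamma$,*
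$$\|M\|\le C,\qquad \|\mathcal LR\|\ge c\|R\|\quad\text{whenever }\operatorname{Tr}E_-R=0.$$
*Moreover, $M(z,0+)$ and the orthogonal projection onto $\mathcal B(z)$ are real analytic outside $\Gamma$.*

*Proof.* **Step 1: bounds for fixed $A$.** Apply (4.1) to GUE matrices and pass to the limit in distribution. Since $\tau$ is faithful, $L^*L+\ell^*\ell\otimes1\ge c$ for every unit row vector $\ell$. Pairing this with $\eta(L^*L+\eta^2)^{-1}$ gives
$$k\eta+\ell V_2\ell^*\ge c\operatorname{Tr}V_2.$$
For $\eta\le1$ we also have $V_2\ge c\eta$. Hence $V_2\ge c\operatorname{Tr}V_2$. The same argument for the tuple $(A_r^*)$ treats $V_1$.

Put $v=\operatorname{Tr}\operatorname{Im}M$, $V=v^{-1}\operatorname{Im}M$, $\kappa=\eta/v$ and $\Sigma=\kappa+\mathcal S[V]$. For $\eta\le1$ we have $c\le V\le1$, $\kappa\le C$ and $\Sigma\ge c$. The imaginary part of (8.1) gives
$$V=M\Sigma M^*=M^*\Sigma M.\tag{8.2}$$
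Thus $\|M\|\le C$. All these quantities are bounded and semialgebraic in $\eta$, so they extend continuously to $\eta=0$. Equations (8.1) and (8.2) still hold there.

**Step 2: the kernel of $\mathcal L$.** Let $\eta\ge0$ and $\mathcal LR=0$. Put $Y=RV^{-1}$ and $D_r=MK_rY-YM^*K_r$. Then
$$\sum_r\operatorname{Tr}(\Sigma D_rVD_r^*)=-\kappa\operatorname{Tr}(YVY^*)-\kappa\operatorname{Tr}(\Sigma YM^*MY^*).\tag{8.3}$$
To check this, put $t=\operatorname{Tr}(\Sigma YVY^*)$ and expand the left side. By (8.2), the two square terms are $t-\kappa\operatorname{Tr}(YVY^*)$ and $t-\kappa\operatorname{Tr}(\Sigma YM^*MY^*)$. Each cross term equals $-t$, because $M\mathcal S[R]M=YV$.

The left side of (8.3) is nonnegative. If $\kappa>0$, it follows that $R=0$.

If $\kappa=0$, then $\eta=0$ and every $D_r$ vanishes. With $Y'=M^{-1}YM^*$, this says $K_rY=Y'K_r$ for $r\ge1$. Consequently $\mathcal S[M]Y=Y'\mathcal S[M^*]$. Adding $M^{-1}Y=Y'(M^*)^{-1}$ and using (8.1) gives $K_0Y=Y'K_0$. Thus $Y$ commutes with every $K_0K_r=A_r^*\oplus A_r$.

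Call $A$ *self-dual* if it is simultaneously similar to $(A_r^*)$. If it is not, Schur's lemma gives
$$Y=\alpha I\oplus\beta I,\qquad\text{so }R=YV\text{ is block diagonal.}\tag{8.4}$$
If also $v>0$, the upper left block of $MY'=YM^*$ gives $\beta=-\alpha$. Then $R=\alpha E_-V$ and $\operatorname{Tr}E_-R=\alpha$.

Call $A$ *critical* if $v=\kappa=0$ at $\eta=0$. If $A$ is neither self-dual nor critical, we have shown that $\mathcal L$ is injective on $\{\operatorname{Tr}E_-R=0\}$ for every $\eta\ge0$. Also $\mathcal L\to\mathrm{id}$ as $\eta\to\infty$. By compactness,
$$\inf\{\|\mathcal LR\|:\ \eta>0,\ \|R\|=1,\ \operatorname{Tr}E_-R=0\}>0.\tag{8.5}$$

**Step 3: self-dual points lie in a curve.** We first note:

$(*)$ On no disc is $\det L_{A(z)}(Y)$ independent of $z$ for every Hermitian matrix tuple $Y$.

Otherwise the same would hold for every complex tuple, since the determinant is a polynomial in the entries. Fix $z_0$ in the disc. The map $R\mapsto\sum A_r(z_0)RA_r(z_0)^*$ preserves positive definiteness, so it has a nonzero eigenvalue $\lambda$. The determinant therefore vanishes at $Y_r=\lambda^{-1}\overline{A_r(z_0)}$. By Lemma 2.1, $\det(z-P(Y))$ would vanish on the whole disc, which is impossible.

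If $A(z)$ were self-dual throughout a disc, the holomorphic function $\det L_{A(z)}(Y)$ would be real for Hermitian $Y$, and hence constant. This contradicts $(*)$. The self-dual set is semialgebraic, so it lies in a curve.

**Step 4: critical points lie in a curve.** Suppose that $A(z)$ is critical throughout a disc. Shrink the disc so that it contains no self-dual point and the values of $M$ and $V$ at $\eta=0$ are real analytic. We work at $\eta=0$.

The diagonal blocks of $M$ vanish, and (8.1) becomes
$$Q^{-1}=I-\sum_rA_rQA_r.$$
Applying $\bar\partial$ shows that $\begin{pmatrix}0&0\\\bar\partial Q&0\end{pmatrix}\in\ker\mathcal L$. By (8.4), $Q$ is holomorphic. Hence so is $T_r=QA_r$, and
$$A_r=\Big(I+\sum_jT_j^2\Big)^{-1}T_r.\tag{8.6}$$
Let $W>0$ and $W'>0$ be the lower right blocks of $V$ and $\Sigma$. By (8.2),
$$W=\sum_rT_rWT_r^*,\qquad W'=\sum_rT_r^*W'T_r.$$

Fix $z_0$, and near it put
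$$g(z)=I-(z-z_0)\,\partial W(z_0)W(z_0)^{-1},\qquad\tilde T_r=gT_rg^{-1},\qquad\tilde W=gWg^*.$$
Both first derivatives of $\tilde W$ vanish at $z_0$. Applying $\partial\bar\partial$ to $\tilde W=\sum\tilde T_r\tilde W\tilde T_r^*$ gives, at $z_0$,
$$\partial\bar\partial\tilde W=\sum_rT_r(\partial\bar\partial\tilde W)T_r^*+\sum_r(\partial\tilde T_r)W(\partial\tilde T_r)^*.$$
Take the trace against $W'$. The left side cancels the first sum, so $\partial\tilde T_r(z_0)=0$ for all $r$.

By (8.6), $gA_rg^{-1}$ has zero derivative at $z_0$. Hence so does every $\det L_{A(z)}(Y)$. Since $z_0$ was arbitrary, this contradicts $(*)$. The critical set is semialgebraic, so it too lies in a curve.

**Step 5: uniformity.** The infimum in (8.5), $\sup_\eta\|M\|$, $M(z,0+)$ and the projection onto $\mathcal B(z)$ are semialgebraic in $z$. Choose $\Gamma$ to contain $\Gamma_0$ and the curves from Steps 3 and 4, and so that these functions are analytic outside it. ∎

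## 9. Proof of Theorem B

Take $\Gamma$ from Proposition 8.1, and fix one family $A(z)$. All estimates below are uniform for $z\in\mathcal K$.

### The density

Put $u_\eta=\frac12\log\operatorname{Det}(H-i\eta)$. It decreases to $u_0=\log\operatorname{Det}L_A(s)$ as $\eta\downarrow0$. Since $\partial_\eta u_\eta=\frac12\operatorname{Tr}\operatorname{Im}M$,
$$0\le u_\eta-u_0\le C\eta.\tag{9.1}$$
Free integration by parts gives $(\mathrm{id}\otimes\tau)(s_r(H-i\eta)^{-1})=MK_rM$. So, for $t=\operatorname{Re}z$ or $\operatorname{Im}z$,
$$\partial_tu_\eta=-\tfrac12\operatorname{Re}\sum_r\operatorname{Tr}\big((\partial_tK_r)MK_rM\big).$$
Outside $\Gamma$, this converges locally boundedly to a real-analytic function. Hence $u_0$ is real analytic there. By Lemma 2.1 so is $U$, which proves part 1.

### The Hermitised local law

Put
$$\mathbf W=-\sum_rK_r\otimes X_r,\qquad\mathbf G=(K_0+\mathbf W-i\eta)^{-1},\qquad\underline{\mathbf G}=N^{-1}\sum_i\mathbf G_{ii}\in M_{2k}(\mathbb C).$$
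An underline always denotes this partial trace. We identify a $2k\times2k$ matrix with its tensor product with $I_N$. Write $a\prec b$ if $|a|\le N^\delta b$ w.o.p. for every $\delta>0$. For a large matrix, $\mathbf G\prec b$ means $\langle x,\mathbf Gy\rangle\prec b$ uniformly over deterministic unit vectors.

We prove that $\Theta=\underline{\mathbf G}-M$ satisfies
$$\|\Theta\|\prec(N\eta)^{-1},\qquad\mathbf G\prec1,\qquad N^{-1+\varepsilon}\le\eta\le N,\tag{9.2}$$
where we may assume $\varepsilon<1$.

Let $\hat{\mathcal S}$ be the deterministic linear map $\mathbf R\mapsto\mathbb E\,\mathbf W\mathbf R\mathbf W$, and fix a large constant $\eta_0$. We use two results of Erdős, Krüger and Schröder [EKS, Theorems 4.1 and 2.1], as in [AK, Propositions 5.2 and 5.3]. They require a bounded expectation, bounded moments and decay of correlations, but no flatness or stability. They apply because $\mathbf W$ consists, up to symmetry, of independent blocks of bounded size.

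* **(E1)** There is $C_*\ge2$ with the following property. If $N^{-1}\le\eta\le\eta_0$ and $\mathbf G\prec N^\gamma$, where $0\le\gamma\le1/5$, then $\hat{\mathbf D}=(\mathbf W+\hat{\mathcal S}[\mathbf G])\mathbf G$ satisfies
$$\hat{\mathbf D}\prec N^{C_*\gamma}(N\eta)^{-1/2},\qquad\|\underline{\hat{\mathbf D}}\|\prec N^{C_*\gamma}(N\eta)^{-1}.$$
* **(E2)** For $\eta_0\le\eta\le N$ we have $\|\underline{\mathbf G}-\underline{\hat{\mathbf M}}\|\prec(N\eta)^{-1}$. Here $\hat{\mathbf M}$ is the solution with positive imaginary part of (8.1) with $\hat{\mathcal S}$ in place of $\mathcal S$.

By independence, $\mathbf R=\hat{\mathcal S}[\mathbf G]-\mathcal S[\underline{\mathbf G}]$ has blocks $\mathbf R_{ij}=N^{-1}\Phi_{ij}[\mathbf G_{ji}]$, where the $\Phi_{ij}$ are bounded deterministic linear maps. Thus $\|\mathbf R\|_{HS}\le C\|\mathbf G\|_{HS}/N$. If $\mathbf G\prec N^\gamma$, then also $\|\mathbf R^*x\|\prec N^{\gamma-1/2}$ for deterministic unit $x$. Together with $\mathbf G^*\mathbf G=\operatorname{Im}\mathbf G/\eta$, these bounds show that (E1) also holds for
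$$\mathbf D=(\mathbf W+\mathcal S[\underline{\mathbf G}])\mathbf G=\hat{\mathbf D}-\mathbf R\mathbf G.$$

Likewise $\|\hat{\mathcal S}[M]-\mathcal S[M]\|\le C/N$. Subtracting the two Dyson equations gives
$$\|\hat{\mathbf M}-M\|\le C\eta^{-2}\big(\|\hat{\mathbf M}-M\|+N^{-1}\big).$$
For large $\eta_0$, (E2) therefore proves (9.2) for $\eta\ge\eta_0$.

For smaller $\eta$, the definitions give
$$(I-M\mathcal S[\Theta])\mathbf G=M(I-\mathbf D),\qquad\mathcal L\Theta=M\mathcal S[\Theta]\Theta-M\underline{\mathbf D}.\tag{9.3}$$
For $L=L_A(X)$, the matrices $LL^*$ and $L^*L$ have the same spectrum. Hence $\operatorname{Tr}E_-\Theta=0$, and Proposition 8.1 gives
$$\|\Theta\|\le C\|\Theta\|^2+C\|\underline{\mathbf D}\|.\tag{9.4}$$

Put $\gamma=\varepsilon/(4C_*)$. Suppose (9.2) holds at some $\eta'\le\eta_0$, and consider $\max(N^{-\gamma}\eta',N^{-1+\varepsilon})\le\eta\le\eta'$. The function $\eta\operatorname{Im}\langle x,\mathbf Gx\rangle$ is increasing in $\eta$, and
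$$|\partial_\eta\langle x,\mathbf Gy\rangle|\le\eta^{-1}\big(\operatorname{Im}\langle x,\mathbf Gx\rangle+\operatorname{Im}\langle y,\mathbf Gy\rangle\big).$$
Integrating gives $\mathbf G\prec N^\gamma$. By (E1), $\mathbf D\prec N^{-\varepsilon/4}$ and $\|\underline{\mathbf D}\|\prec N^{-3\varepsilon/4}$.

A polynomially fine grid makes the last bound simultaneous in $\eta$. Continuity from $\eta'$ and (9.4) then give $\|\Theta\|\le C\|\underline{\mathbf D}\|$ w.o.p. throughout the interval. The first identity in (9.3) now gives $\mathbf G\prec1$, because $I-M\mathcal S[\Theta]$ is a $2k\times2k$ matrix with bounded inverse. Applying (E1) again, with exponent $0$, gives $\|\Theta\|\prec(N\eta)^{-1}$. Finitely many such steps prove (9.2).

### From the resolvent to the eigenvalues

Put $h_\eta(z)=\frac12\log\det(L^*L+\eta^2)-Nu_\eta(z)$ and $\eta_1=N^{-1+\varepsilon}$. We have $\partial_\eta h_\eta=\frac N2\operatorname{Im}\operatorname{Tr}\Theta$, and $|h_N|\le1$ w.o.p. Integrating (9.2), with a grid in $(z,\eta)$, gives $\sup_{\mathcal K}|h_{\eta_1}|\prec1$. By (9.1), w.o.p. and simultaneously for $z\in\mathcal K$,
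$$-N^\varepsilon-\frac12\sum_l\log\Big(1+\frac{\eta_1^2}{\sigma_l^2}\Big)\le h_0(z)\le CN^\varepsilon.$$

For almost every fixed $z$, $L$ is almost surely invertible. Apply Propositions 4.1 and 6.2, with Remark 6.3. With probability at least $1-CN^{-4c}$, the sum on the left is at most
$$C\log^4N+\sum_{l\ge1}\log(1+CN^{2\varepsilon}/l^2)\le CN^\varepsilon.$$
Here $c>0$ depends only on $P$. It can be taken arbitrarily large if $\xi$ has a bounded density.

Now sum over the factors of Lemma 2.1. The function
$$h(w)=N(U_N-U)(z_0+\varrho w),\qquad w\in2\mathbb D,$$
is w.o.p. at most $CN^\varepsilon$ everywhere. By Fubini and Markov's inequality, with probability at least $1-CN^{-2c}$, we have $|h|\le CN^\varepsilon$ on $\mathbb D$ outside a set of area $N^{-2c}$.

We control this exceptional set by subharmonicity. By part 1, $\Delta h\ge-CN\varrho^2$. So, for suitable constants,
$$g(w)=C'(N^\varepsilon+N\varrho^2)-CN\varrho^2|w|^2-h(w)$$
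is nonnegative and superharmonic on $2\mathbb D$. The weak Harnack inequality in the plane gives $\|g\|_{L^2(\mathbb D)}\le C\inf_{\mathbb D}g$. Therefore $\|h\|_{L^2(\mathbb D)}\le C(N^\varepsilon+N\varrho^2)$. Cauchy–Schwarz on the exceptional set yields
$$\|h\|_{L^1(\mathbb D)}\le C(N^\varepsilon+N^{1-c}\varrho^2).$$
By Green's formula, the difference in Theorem B equals $\frac1{2\pi}\int_{\mathbb D}h\,\Delta f$. This proves parts 2 and 3. ∎
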